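\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\sO{{\mathcal O}}
\newcommand\sA{{\mathcal A}}
\newcommand\sB{{\mathcal B}}
\newcommand\sD{{\mathcal D}}
\newcommand\sE{{\mathcal E}}
\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sK{{\mathcal K}}
\newcommand\sP{{\mathcal P}}
\newcommand\sR{{\mathcal R}}
\newcommand\sT{{\mathcal T}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fq{{\mathfrak q}}
\newcommand\fs{{\mathfrak s}}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
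\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\eps{\varepsilon}

\title[Metric rigidity and the decomposition of Hodge bundles]
{Metric rigidity and the decomposition of Hodge bundles over a base of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties. We prove that, after a generically finite base change, $f_*\omega_{X/Y}$ is a direct sum of bundles $\sR\otimes p^*\sB$, where $\sB$ is big on the target of a fibration $p$, and $\sR$ has only one singular hermitian metric with semi-positive curvature, up to scale. The factors $\sR$ are exactly the obstruction to generic semi-ampleness. This refines the decomposition theorems of Fujita and Catanese--Kawamata, and extends Mok's metric rigidity theorem from locally symmetric varieties to variations of Hodge structure.
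\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to Y$ be a surjective morphism of smooth complex projective varieties. When $Y$ is a curve, Fujita's theorem \cite{F,CD} splits $f_*\omega_{X/Y}$ into a hermitian flat bundle and an ample bundle. Catanese and Kawamata \cite{CK} proved a version over any base, and Lombardi and Schnell \cite{LS} extended it to $f_*\omega_{X/Y}^{\otimes m}$ by means of singular hermitian metrics. In these theorems the second summand is \emph{generically ample}, that is, ample on a general complete intersection curve.

Generic ampleness says little about positivity on $Y$ itself. For pluricanonical direct images much more is known: if $f$ has maximal variation and its fibers have good minimal models, then $f_*\omega_{X/Y}^{\otimes m}$ is big for suitable $m$ \cite{Ka}. The case $m=1$ is different. The Hodge bundle of the universal curve is generically ample, and yet none of its symmetric powers has a section. To describe the structure in this case we replace the words ``ample'' and ``flat'' in Fujita's theorem as follows.

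\begin{defn}
A vector bundle $\sB$ on a smooth projective variety is \emph{big} (in the sense of Viehweg) if $S^k\sB\otimes A^{-1}$ is generically generated by global sections for some ample line bundle $A$ and some $k>0$. A nonzero vector bundle $\sR$ is \emph{metrically rigid} if it admits a singular hermitian metric with semi-positive curvature, and any two such metrics differ by a constant factor.
\end{defn}

Irreducible hermitian flat bundles are metrically rigid. Our main result shows that the two classes account for all Hodge bundles.

\begin{theorem}\label{thm:main}
Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties. There is a generically finite surjective morphism $Y'\to Y$ from a smooth projective variety with the following property. If $f'\colon X'\to Y'$ is a resolution of the components of $X\times_YY'$ that dominate $Y'$, then for every $j\geq0$
\[
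R^jf'_*\omega_{X'/Y'}\;\simeq\;\bigoplus_i\,\sR_i\otimes p_i^*\sB_i .
\]
Here $p_i\colon Y'\to Z_i$ is a fibration onto a smooth projective variety, $\sB_i$ is a big vector bundle on $Z_i$, and $\sR_i$ is metrically rigid, both on $Y'$ and on a very general fiber of $p_i$.
\end{theorem}

The shape of the decomposition is that of the theorem of Chen and Jiang on abelian varieties \cite{CJ}, with metrically rigid bundles in the place of torsion line bundles. Over a curve the $\sR_i$ are flat. In general they are tensor products of flat bundles and pullbacks of homogeneous bundles on bounded symmetric domains, and they are often generically ample.

Fujita asked whether $f_*\omega_{X/Y}$ is semi-ample. Over a curve the only obstruction is a flat summand with infinite monodromy, and it does occur \cite{CD}. Call a vector bundle $\sE$ \emph{generically semi-ample} if the stable base locus of $\sO_{\PP(\sE)}(1)$ does not dominate the base. We obtain the exact obstruction in any dimension.

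\begin{cor}\label{cor:semiample}
For the decomposition constructed in Theorem \ref{thm:main}, the bundle $R^jf'_*\omega_{X'/Y'}$ is generically semi-ample if and only if $\sR_i\simeq\sO_{Y'}$ for all $i$.
\end{cor}

The proof in \cite{LS} rests on the fact that a flat quotient of a semi-positively curved sheaf splits off. It turns out that many generically ample bundles have this property too.

\begin{theorem}\label{thm:abelian}
Let $U$ be the complement of a simple normal crossing divisor in a smooth projective variety $Y$. Let $\sA\to U$ be a polarized abelian scheme of relative dimension $g$, whose monodromy is unipotent at infinity and Zariski dense in $\mathrm{Sp}_{2g}$, and let $\sE$ be its Hodge bundle on $Y$. If the family has more than $g$ moduli, then:
\begin{enumerate}
\item[(i)] $\sE$ is metrically rigid, and $H^0(Y,S^m\sE)=0$ for all $m>0$;
\item[(ii)] if $\sF$ is a reflexive sheaf having a singular hermitian metric with semi-positive curvature, then every nonzero morphism $\sF\to\sE$ is a split surjection;
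\item[(iii)] if the Hodge bundle of a second polarized abelian scheme $\sA'\to U$, with unipotent monodromy at infinity, has a nonzero morphism to $\sE$, then $\sA$ is an isogeny factor of $\sA'$.
\end{enumerate}
\end{theorem}

In particular the vector bundle $\sE$ determines such a family up to isogeny. With at most $g$ moduli, $\sE$ is instead the pullback of a big bundle after a base change.

The heart of the paper is the rigidity statement, Theorem \ref{thm:rigid}. Its model is the theorem of Mok \cite{Mo1,Mo2} and To \cite{To} on hermitian metrics over locally symmetric varieties. From there we take the idea of studying a metric along the null directions of the curvature and then polarizing. In our setting the base is an arbitrary variety, the metrics are singular, and the monodromy need not be a lattice. We use the Ax--Schanuel theorem \cite{BCFN,BT} as a substitute for homogeneity, and we prove the ergodicity statement that is needed by an adiabatic limit. The dimension count of \S\ref{sec:hodge} is modelled on the study of the Betti map in \cite{ACZ,Ga}. Among related results, Green and Griffiths \cite{GG} study the positivity of Hodge vector bundles through their curvature, Fu and Xiao \cite[Theorem 1.2]{FX} prove (following work of OpenAI) a descent theorem for Hodge line bundles, and Patel \cite{Pa} shows that the Hodge bundle on $\mathcal M_g$ has no nontrivial subbundles.

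Theorem \ref{thm:main} is proved in \S\ref{sec:proof}. The applications and some examples are in \S\ref{sec:appl}.

\section{Hodge bundles and monodromy}\label{sec:hodge}

Throughout, $Y$ is a smooth projective variety of dimension $n$, and $U$ is the complement of a simple normal crossing divisor $D$. When we shrink $U$, we blow up $Y$ so that this remains true. We fix a K\"ahler form $\eta$ of Poincar\'e type on $U$. It is complete, has finite volume, and dominates a K\"ahler form on $Y$. Set $\ell=\prod(-\log|s_i|^2)$, where the $s_i$ define the components of $D$ and have small norm. Then $\log\ell\in L^2(U,\eta)$.

We follow \cite[\S\S16--19]{HPS} for singular hermitian metrics. A \emph{psh form} on a vector bundle is a family $H$ of positive semi-definite hermitian forms such that $\log H(u,u)$ is plurisubharmonic, or $\equiv-\infty$, for every local holomorphic section $u$. Then $\log H$ is plurisubharmonic on the total space. The coefficients of $H$ are linear combinations of locally bounded plurisubharmonic functions, so they lie in $W^{1,2}_{\rm loc}$. Sums and pullbacks of psh forms are psh. The metrics with semi-positive curvature on $\sR$ are the duals of the psh forms on $\sR^*$ that are definite almost everywhere. Thus, if $h$ is one such form, $\sR$ is metrically rigid if and only if every psh form on $\sR^*$ is a constant multiple of $h$.

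By \emph{polarization} we mean the following principle. If $W$ is a connected complex manifold, a function on $W\times W$ which is holomorphic in one variable, antiholomorphic in the other, and zero on the diagonal, is zero.

\subsection{The setting}
Let $G=G_1\times\dots\times G_r$ be a simply connected semisimple group over $\QQ$, written as the product of its almost simple factors over $\QQ$, and let $\fg$ be its complex Lie algebra.

\begin{defn}
A \emph{$G$-variation} on $U$ consists of a homomorphism $\rho\colon\pi_1(U)\to\Lambda_1\times\dots\times\Lambda_r$ with Zariski dense image in $G$, where $\Lambda_i\subset G_i(\QQ)$ is a neat arithmetic subgroup, and a variation of Hodge structure of weight $0$ on $\mathrm{Ad}\,\rho$ which is compatible with the bracket and polarized by the negative of the Killing form.
\end{defn}

The local monodromies are then unipotent. The Hodge decomposition $\fg=\bigoplus\fg^j$ at $y\in U$ is the eigenspace decomposition of an element $\xi_y\in\fg$, and the Higgs field is a map $\theta\colon T_yU\to\fg^{-1}$, $v\mapsto\theta_v$. Every simple ideal $\fs\subset\fg$ is graded and defined over $\RR$. We call it \emph{compact} if $\fs=\fs^0$.

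Let $V$ be an irreducible complex representation of $G$. The eigenspaces of $\xi_y$ turn it into a complex variation of Hodge structure, polarized by a flat hermitian form $S$. Let $E=E_V$ be the holomorphic subbundle belonging to the largest eigenvalue. The Hodge metric $\langle\,,\rangle$ on $E$ is the restriction of $S$. We write $\nabla$ for its Chern connection, $h$ for the dual metric on $E^*$, and $e^*=\langle\,\cdot\,,e\rangle$. The following facts are standard \cite{Sc,CKS}.
\begin{enumerate}
\item[(H1)] $E$ has a canonical extension to a nef vector bundle $\sE=\sE_V$ on $Y$, compatibly with pullbacks and tensor operations, and $h$ extends to a psh form on $\sE^*$.
\item[(H2)] There are constants $C,N$ and a smooth metric $h_0$ on $\sE^*$ with $|\theta_v|\leq C|v|_\eta$ and $h\geq\ell^{-N}h_0$.
\item[(H3)] The flat derivative of a section $e$ of $E$ is $\nabla e+\theta e$. Let $\PP(E)$ be the bundle of lines in $E^*$, and $\omega\geq0$ the curvature form of $\sO(1)$. At the point $[e^*]$, with $|e|=1$, it is the sum of the Fubini--Study form on vertical vectors and of $v\mapsto|\theta_ve|^2$ on $\nabla$-horizontal vectors.
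\end{enumerate}
So $\ker\omega$ at $[e^*]$ is the horizontal lift of
\[
N_e=\{v\in T_yU\mid\theta_ve=0\}.
\]

For $I\subset\{1,\dots,r\}$ put $G_I=\prod_{i\in I}G_i$, and write $V=V_I\otimes V_{I^c}$. We define two integers:
\[
d(I)=\dim\{v\in T_yU\mid\theta_v\in\fg_I\}\quad(y\text{ general}),\qquad
c(I)=\min_{0\neq e\in E_y}\dim\fg_I^{<0}e .
\]
The period map of the $G_{I^c}$-variation factors through an algebraic morphism \cite[Theorem 1.1]{BBT}. After shrinking $U$ we get a fibration $p_I\colon Y\to Z_I$ of relative dimension $d(I)$, such that this variation is pulled back from an open subset of $Z_I$.

The space $E_y$ is an irreducible representation of $\fg^0$. Let $\Sigma_y$ be the unique closed orbit of the corresponding group in the space of lines in $E_y$; it spans $E_y$. By semicontinuity the minimum $c(I)$ is attained on $\Sigma_y$. Since the points of $\Sigma_y$ are decomposable tensors, $c$ is additive on disjoint unions. The $\Sigma_y$ form an algebraic fiber bundle $\pi\colon\Sigma\to U$, and each of them lies in the closed orbit $O$ of $G(\CC)$ in the space of lines in $V$. We use the same letter for a nonzero vector and the line it spans.

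\subsection{The Ax--Schanuel theorem}
We use the following form of \cite[Theorem A]{BCFN}; see also \cite{BT}.

\begin{theorem}\label{thm:AS}
Let $\sP\to T$ be an algebraic flat principal bundle with regular singularities over a smooth variety, under a connected semisimple group $G'$, with Zariski dense monodromy. If $L\subset\sP$ is a connected horizontal complex submanifold with Zariski dense image in $T$, then the Zariski closure of $L$ has dimension at least $\dim L+\dim G'$.
\end{theorem}

A point $y\in U$ is \emph{very general} if it is Hodge generic and computes all the numbers $d(I)$. Let $L\subset U$ be a small connected complex submanifold through such a point, and $T$ its Zariski closure. By \cite[Theorem 1]{An} the connected monodromy group of $T$ is normal in $G$, so it equals $G_J$ for some $J$. We call $J$ the \emph{type} of $L$. The $G_{J^c}$-variation has finite monodromy on $T$, hence constant period map, and therefore $\dim T\leq d(J)$.

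For a projective $G(\CC)$-variety $M$, denote by $M_U\to U$ the associated algebraic flat bundle.

\begin{lemma}\label{lem:AS}
Let $L$ be of type $J$, and fix a flat trivialization near $L$.
\begin{enumerate}
\item[(i)] For $x\in M$, the Zariski closure of $L\times\{x\}$ in $M_U$ has dimension at least $\dim L+\dim G_Jx$.
\item[(ii)] If a fixed vector $0\neq e\in V$ lies in $E_y$ for all $y\in L$, then $\dim L\leq d(J)-c(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink $L$ and replace $T$ by a finite \'etale cover of its smooth locus. We get a flat principal $G_J$-bundle $\sP\to T$ and a horizontal lift of $L$. By Theorem \ref{thm:AS} the Zariski closure $W$ of the lift has dimension at least $\dim L+\dim G_J$.

The map $\sP\to M_U$, $q\mapsto qx$, has fibers of dimension $\dim G_J-\dim G_Jx$. This gives (i). In (ii), $W$ is contained in $\{q\mid qe\in E\}$. At a point of this set, the derivative of $q\mapsto qe\bmod E$ along the fiber of $\sP$ has rank $\dim\fg_J^{<0}(qe)\geq c(J)$. Hence $\dim W\leq\dim T+\dim G_J-c(J)$.
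\end{proof}

\begin{prop}\label{prop:big}
If $d(J)\leq c(J)$ for all $J$, then $\sE$ is big.
\end{prop}

\begin{proof}
If not, the augmented base locus of $\sO_{\PP(\sE)}(1)$ dominates $Y$ \cite{BKK}. By Nakamaye's theorem \cite[\S10.3]{La} there is a subvariety $W\subset\PP(\sE)$ dominating $Y$ on which $\sO(1)$ is not big. By \cite{Bo} the form $\omega$ is then degenerate at every smooth point of $W$ over $U$. On an open set where $\omega|_W$ has constant rank, its kernel is tangent to a foliation by complex submanifolds of positive dimension. Take a small leaf through a point lying over a very general point. By (H3) it maps isomorphically to a submanifold $L\subset U$, along which the line $\CC e^*$ is parallel and has curvature zero. So we can choose $e$ along $L$ with $\nabla e=0$, and we also have $\theta e=0$. Thus $e$ is flat along $L$, and Lemma \ref{lem:AS}(ii) gives the contradiction $0<\dim L\leq d(J)-c(J)$.
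\end{proof}

\section{Metric rigidity}\label{sec:rigid}

We keep the notation of \S\ref{sec:hodge} and set $k=n-c(\{1,\dots,r\})$.

\begin{theorem}\label{thm:rigid}
If $d(J)-c(J)<k$ for every proper subset $J\subsetneq\{1,\dots,r\}$, then $\sE$ is metrically rigid.
\end{theorem}

If $G$ is trivial this is the maximum principle. In the rest of the section we assume the hypothesis of the theorem and that $G$ is nontrivial, so that $k>d(\emptyset)\geq0$. We may shrink $U$ at will, because psh forms pull back.

\subsection{Null leaves}
In a flat trivialization the inclusions $\Sigma_y\subset O$ define a local holomorphic map $\delta\colon\Sigma\to O$. At $(y,e)$ we have
\[
T_eO=(\fg^0e\oplus\fg^{<0}e)/\CC e,\qquad
\operatorname{im}d\delta=(\fg^0e\oplus\theta(T_yU)e)/\CC e,\qquad
\ker d\delta\simeq N_e .
\]
In particular $\dim\Sigma=\dim O+k$ and $\dim N_e\geq k$. Let $\Sigma^\circ$ be the Zariski open set where $\dim N_e$ is minimal. We call the local fibers of $\delta$ on $\Sigma^\circ$, and also their isomorphic images in $U$, the \emph{null leaves}.

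By Lemma \ref{lem:AS}(ii) and the hypothesis, \emph{a null leaf through a very general point has dimension $k$ and type $\{1,\dots,r\}$}. So $\delta$ is a submersion on $\Sigma^\circ$, and $\fg^{\leq-2}e=0$.

Let $\fs\subset\fg$ be a simple ideal acting nontrivially on $V$. Choose a Borel subalgebra in $\fg^{\geq0}$ which fixes the line $e$, and a Cartan subalgebra of it containing $\xi_y$. The lowest root vector of $\fs$ does not kill $e$, so its degree is at least $-1$. Therefore
\begin{equation}\label{eq:herm}
\fs=\fs^{-1}\oplus\fs^0\oplus\fs^1 .
\end{equation}
Either $\fs$ is compact, or $\fs^{\geq0}$ is a maximal parabolic subalgebra and the period domain of $\fs$ is a bounded symmetric domain.

\begin{lemma}\label{lem:stab}
Let $M$ be a projective $G(\CC)$-variety, and $\mu\colon\Sigma\dashrightarrow M_U$ a rational map over $U$ which is constant along null leaves in flat trivializations. Then $\mu(y,e)$, where defined, is fixed by the stabilizer $P_e\subset G(\CC)$ of the line $e$.
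\end{lemma}

\begin{proof}
The assertion is a closed condition, so we may assume that $(y,e)\in\Sigma^\circ$ and that $y$ is very general. Apply Lemma \ref{lem:AS}(i) to the null leaf through $(y,e)$ and to the point $x=(e,\mu(y,e))\in O\times M$. The Zariski closure in question lies in the graph of $\mu$, of dimension $k+\dim O$. Hence $\dim Gx\leq\dim O$, and a subgroup of finite index in $P_e$ fixes $\mu(y,e)$. But $P_e$ is parabolic, hence connected.
\end{proof}

Let $\sT\subset T_Y$ be the smallest algebraic foliation which generically contains the spaces $N_e$ for all $(y,e)\in\Sigma^\circ$. A \emph{plaque} is a small connected open piece of a leaf.

\begin{prop}\label{prop:fol}
The sum of the simple ideals of $\fg$ acting nontrivially on $V$ splits into two ideals $\fa\oplus\fb$, so that $V=V_\fa\otimes V_\fb$ and $E=E_\fa\otimes E_\fb$, and after shrinking $U$ the following hold.
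\begin{enumerate}
\item[(i)] The component $\theta_\fa\colon T_U\to\fa^{-1}$ is surjective, with kernel $\sT$.
\item[(ii)] On a plaque of $\sT$, every parallel endomorphism of $E_\fb$ is a scalar.
\end{enumerate}
\end{prop}

\begin{proof}
The foliation $(d\pi)^{-1}\sT$ contains $\ker d\delta$, so it is locally the pullback of a foliation on an open subset of $O$. The subspace
\[
K(y,e)=d\delta\big((d\pi)^{-1}\sT\big)\subset T_eO
\]
is therefore constant along null leaves. It depends rationally on $(y,e)$, so it is $P_e$-invariant by Lemma \ref{lem:stab}. The weights of $T_eO$ have multiplicity one, and hence there are only finitely many invariant subspaces. It follows that generically $K(y,e)=\sK_e$ for a single $G(\CC)$-invariant distribution $\sK$ on $O$. Being integrable on an open set, $\sK$ is integrable.

Consequently $\fq=\{x\in\fg\mid xe\in\sK_e\}$ is a parabolic subalgebra. It contains $\fg^{\geq0}$, since $K(y,e)\supset T_e\Sigma_y$. For each simple ideal $\fs$ acting nontrivially, \eqref{eq:herm} shows that $\fq\cap\fs$ is $\fs^{\geq0}$ or $\fs$. Let $\fa$ be the sum of those with $\fq\cap\fs=\fs^{\geq0}$, and $\fb$ the sum of the others. Then $\fg/\fq=\fa^{-1}$, and $\fb$ has no compact factor. As $\delta$ is a submersion, $\theta\colon T_yU\to\fg/\fq$ is surjective with kernel $\sT_y$. This proves (i).

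Let $\Pi$ be a plaque through $y$. Since $\fq\supset\fb$, the factor $e_\fb$ of $e=e_\fa\otimes e_\fb$ fills an open subset of the closed orbit $O_\fb$ as $(y,e)$ runs through $\Sigma|_\Pi$. In a flat trivialization set
\[
C_y=\{x\in\operatorname{End}V_\fb\mid xE_{\fb,y'}\subset E_{\fb,y'}\text{ for all }y'\in\Pi\}.
\]
This space is defined by the vanishing at $y$ of all derivatives along $\sT$ of the map $E_\fb\to V_\fb/E_\fb$ induced by $x$. So it depends rationally on $y$, and it is constant along plaques. By Lemma \ref{lem:stab} it is stable under the stabilizers of all points of an open subset of $O_\fb$, and therefore under $\fb$.

Suppose that $C_y$ has a nontrivial irreducible $\fb$-submodule, and let $x$ be a lowest weight vector of it, for a Borel subalgebra chosen as before. Since $\fb$ has no compact factor, $x$ has negative degree for $\xi_y$. But $xe_\fb\in E_{\fb,y}$, so $xe_\fb=0$. The negative root vectors commute with $x$ and generate $V_\fb$ from $e_\fb$. Thus $x=0$, which is absurd. By Schur's lemma $C_y=\CC$.

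We conclude with Calabi's argument \cite{Ca}. If (ii) fails, then $E_\fb|_\Pi=E'\oplus E''$ is an orthogonal sum of nonzero holomorphic subbundles. Let $V',V''\subset V_\fb$ be the spans of their fibers. They are $S$-orthogonal by polarization. Their sum contains an open subset of $O_\fb$, so it is $V_\fb$, and it is direct because $S$ is nondegenerate. The projection onto $V'$ is then a non-scalar element of $C_y$.
\end{proof}

\subsection{Plurisubharmonic forms along the foliation}

\begin{prop}\label{prop:hol}
Let $H$ be a psh form on a vector bundle $\sG$ over $U$. Let $\iota\colon E^*\to\sG$ be a morphism such that $\iota^*H$ extends to a psh form on $\sE^*$. Define $\sigma\colon\sG\to E^*$ by $h(\sigma w,u)=H(w,\iota u)$. Then $\bar\partial_{\bar v}\sigma=0$ for every local section $v$ of $\sT$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\Sigma^*\subset\PP(E)$ be the image of $\Sigma$ under the diffeomorphism $e\mapsto e^*$. It is the bundle of closed orbits in the dual representation, so it is a complex submanifold, and it is preserved by parallel transport. The kernel of $\omega|_{\Sigma^*}$ has dimension at least $k$ everywhere, and over $\Sigma^\circ$ it is tangent to the null leaves. Put $\nu=\dim O$ and
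\[
\Omega=\omega^\nu\wedge\eta^{k-1},\qquad\phi=\log\Big(1+\frac{\iota^*H}{h}\Big)\qquad\text{on }\Sigma^*.
\]
Then $\Omega$ is closed and positive, $\omega\wedge\Omega=0$, and $dd^c\phi\geq-\omega$. Hence $dd^c\phi\wedge\Omega\geq0$. By (H2) we have $0\leq\phi\leq C(1+\log\ell)$.

As $\eta$ is complete, there are compactly supported functions $\chi_j\nearrow1$ on $U$ with $|d\chi_j|_\eta\leq1/j$. Integrating by parts in $\int\chi_j^2\phi\,dd^c\phi\wedge\Omega\geq0$ and using the Cauchy--Schwarz inequality, we find
\[
\int\chi_j^2\,d\phi\wedge d^c\phi\wedge\Omega\;\leq\;4\int\phi^2\,d\chi_j\wedge d^c\chi_j\wedge\Omega\;\leq\;\frac{C}{j^2}\int_U(1+\log\ell)^2\,\eta^n .
\]
The last step uses that the horizontal part of $\omega$ is at most $C\eta$. Letting $j\to\infty$, we see that $d\phi$ vanishes almost everywhere along the null leaves. So $\phi$ is constant on almost every null leaf.

\emph{Step 2.} Locally on $\Sigma^\circ$, normalize $e$ by composing $\delta$ with a holomorphic section of the tautological line bundle of $O$. Then $e$ is flat along null leaves. Along them $e^*$ is parallel, hence holomorphic of constant length. By Step 1, $H(\iota e^*,\iota e^*)$ is constant on almost every null leaf $L$.

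Let $w$ be a local holomorphic section of $\sG$, and put $F=H(w,\iota e^*)=(\sigma w)(e)$. Evaluating $H$ on $\iota e^*+tw$ shows that $2\operatorname{Re}(tF)+|t|^2H(w,w)$ is plurisubharmonic on $L$ for all $t\in\CC$. Divide by $|t|$ and let $t\to0$ along rays: this gives $\partial\bar\partial F=0$ on $L$. The same holds for $zw$, where $z$ is a coordinate function, so $\bar\partial F=0$ on $L$. As $\sigma\in W^{1,2}_{\rm loc}$, Fubini's theorem shows that for almost every $y$
\begin{equation}\label{eq:null}
\big(\bar\partial_{\bar v}(\sigma w)\big)(e)=0\qquad\text{for all }e\in\Sigma^\circ_y\text{ and }v\in N_e .
\end{equation}

\emph{Step 3.} For fixed $y$, the pairs of vectors $(e,v)$ in \eqref{eq:null} form a connected complex manifold. The left side of \eqref{eq:null} is linear in $e$ and antilinear in $v$. By polarization it still vanishes when $e$ and $v$ are taken from two different pairs. Since $\Sigma_y^\circ$ spans $E_y$, we get $\bar\partial_{\bar v}\sigma=0$ for all $v$ in the span of the $N_e$. The holomorphic vector fields with this property are closed under brackets, and the proposition follows.
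\end{proof}

\subsection{Ergodicity}
To deal with $\fa$ we need to show that a certain foliation is ergodic. For Riemannian foliations on compact manifolds one would use Molino's theory \cite{Mol}, as in \cite{CT}; singular foliations of codimension one are treated in \cite{Tou}. Our foliation is singular and has arbitrary codimension, so we first reduce to real-analytic functions. A function is called \emph{basic} if its derivative along the leaves vanishes in the sense of distributions.

\begin{lemma}\label{lem:adiabatic}
Let $(W,\gamma)$ be a connected complete K\"ahler manifold of finite volume. Let $\beta\leq\gamma$ be a $(1,1)$-form which is locally the pullback of a real-analytic K\"ahler form in dimension $a\geq1$ by a holomorphic submersion with fibers of dimension $b\geq1$. If the foliation $\ker\beta$ has a non-constant bounded real basic function $\psi$, then it has a non-constant real-analytic basic function.
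\end{lemma}

\begin{proof}
For $0<\eps\leq1$ put $\gamma_\eps=\beta+\eps\gamma$. As $\eps\to0$, the finite measures $\mu_\eps=\eps^{-b}\gamma_\eps^{a+b}$ decrease to a positive multiple $\mu$ of $\beta^a\wedge\gamma^b$. Let $\Delta_\eps=-\operatorname{tr}_{\gamma_\eps}dd^c$, a nonnegative self-adjoint operator on $L^2(\mu_\eps)$. Let $\Delta$ be the transverse Laplacian of $\beta$, which acts on basic distributions. For compactly supported $u$, the K\"ahler condition gives
\[
\|dd^cu\|_{\gamma_\eps}=\|\Delta_\eps u\|\qquad\text{in }L^2(\mu_\eps).
\]
By completeness this holds on the whole domain of $\Delta_\eps$.

Let $F(s)$ be one of the functions $(1+s)^{-1}$ or $s^je^{-ts}$, with integers $j\geq0$ and $t\geq1$, and put $u_\eps=F(\Delta_\eps)\psi$. Then
\[
u_\eps,\qquad\Delta_\eps u_\eps,\qquad|du_\eps|_{\gamma_\eps},\qquad|dd^cu_\eps|_{\gamma_\eps}
\]
are bounded in $L^2(\mu_\eps)$ uniformly in $\eps$, hence in $L^2(\mu)$. Choose a sequence $\eps\to0$ along which $u_\eps$ converges weakly for every $F$, and call the limit $u=u(F)$. The derivative of $u_\eps$ along the leaves is $O(\sqrt\eps)$ in $L^2(\mu)$, so $u$ is basic. The weak limit $u'$ of $\Delta_\eps u_\eps$ is either $\psi-u$ or $u(sF)$, so it is basic too.

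We claim that $u'=\Delta u$. The $\gamma$-orthogonal complement $Q$ of the leaves is also their $\gamma_\eps$-orthogonal complement, and $\gamma_\eps|_Q\to\beta|_Q$. So the part of the trace $\Delta_\eps u_\eps$ coming from $Q$ converges weakly to $\Delta u$ on compact sets. The remaining part $w_\eps$ is given by
\[
w_\eps\,\beta^a\wedge\gamma^b=-\frac b\eps\,dd^cu_\eps\wedge\beta^a\wedge\gamma^{b-1}.
\]
It satisfies $|w_\eps|\leq\sqrt b\,|dd^cu_\eps|_{\gamma_\eps}$, so it converges weakly in $L^2(\mu)$ to the basic function $w=u'-\Delta u$. On the other hand, if $g$ is bounded and basic, the current $g\,\beta^a\wedge\gamma^{b-1}$ is closed. Integrating by parts against cut-off functions with small gradient gives $\int gw_\eps\,d\mu=0$ for each $\eps$. Taking for $g$ the sign of $w$, we obtain $w=0$.

The claim shows that $\Delta^ju(e^{-ts})=u(s^je^{-ts})$ has $L^2$-norm at most $C\,j!$ for all $j$. By the theorem of Kotake and Narasimhan \cite{KN}, a bound $C^{j+1}(2j)!$ for the iterates of an analytic elliptic operator of order two implies analyticity. So the functions $u(e^{-ts})$ are real-analytic. Suppose they are all constant. As $(1+s)^{-1}$ is a uniform limit on $[0,\infty)$ of linear combinations of the $e^{-ts}$, the function $u=u((1+s)^{-1})$ is then constant. So is $\psi=u+\Delta u$, a contradiction.
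\end{proof}

Assume that $\fa\neq0$. Let $\mathsf A$ be the corresponding factor of $G(\RR)$, and $\sD=\mathsf A/\mathsf K$ its period domain. By \eqref{eq:herm} it is a bounded symmetric domain or a point. By Proposition \ref{prop:fol}(i), the period map $\tilde U\to\sD$ from the universal cover is a submersion defining $\sT$.

Let $\Sigma_\fa\to U$ be the bundle of closed orbits of $E_\fa$. Over $\tilde U$ it is the pullback of a holomorphic fiber bundle $O^+\to\sD$ on which $\mathsf A$ acts transitively. The maps to $O^+$ define a holomorphic foliation on $\Sigma_\fa$, whose leaves are the flat lifts of the leaves of $\sT$.

\begin{prop}\label{prop:ergodic}
Every bounded basic function on $\Sigma_\fa$ is constant.
\end{prop}

\begin{proof}
The manifold $O^+$ has an invariant K\"ahler form: add a large multiple of the Bergman form of $\sD$ to the curvature of the relative hyperplane bundle. Let $\beta$ be its pullback to $\Sigma_\fa$. Then $\gamma=\beta+\eta$ is complete, and has finite volume by (H2). If the proposition fails, Lemma \ref{lem:adiabatic} provides a non-constant real-analytic basic function $g$.

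Consider the connected manifold $\tilde W=\tilde U\times_\sD\mathsf A$ and the principal $\mathsf K$-bundle $W=\pi_1(U)\backslash\tilde W$ over $U$. The submersion $\tilde W\to\mathsf A$ is equivariant for left translations. The pullback of $g$ to $\tilde W$ is locally a function on $\mathsf A$, so we can differentiate it along left- and right-invariant vector fields. Its iterated left-invariant derivatives descend to $W$.

The right-invariant vector fields which kill $g$ form a proper subspace $\mathfrak l\subset\operatorname{Lie}\mathsf A$. It is stable under monodromy, so it is an ideal. Write $\mathsf A=\mathsf L\times\mathsf A'$ accordingly, with $\mathsf A'$ nontrivial. Left- and right-invariant fields commute and $g$ is analytic. So a right-invariant field lies in $\mathfrak l$ as soon as it kills all iterated left-invariant derivatives of $g$ at one point. Hence, near any point of $W$, finitely many of these derivatives form a system of coordinates on $\mathsf A'$. They are globally defined and constant on the leaves of the foliation of $W$ defined by $\tilde W\to\mathsf A'$. Thus each point of $W$ has a neighborhood meeting every such leaf in at most one plaque.

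Let $\sD'$ be the period domain of $\mathsf A'$, and $\sT'\supset\sT$ the foliation of $U$ defined by $\tilde U\to\sD'$. Its leaves are the images of the leaves in $W$. Since $\mathsf K$ is compact, each point of $U$ has a neighborhood meeting every leaf of $\sT'$ in a bounded number of plaques. In particular the leaves are closed. Let $\beta'\leq C\eta$ be the pullback of the Bergman form of $\sD'$, and $a'=\dim\sD'$. If $Q$ is a small transversal and $T_q$ is the leaf through $q\in Q$, then
\[
\int_Q\operatorname{vol}_\eta(T_q)\,(\beta')^{a'}\;\leq\;C\int_U(\beta')^{a'}\wedge\eta^{n-a'}\;<\;\infty .
\]
So almost every leaf has finite volume, and is algebraic by the theorems of Bishop \cite{Bi} and Chow.

Choose an algebraic leaf through a very general point. It contains a null leaf, so its monodromy is Zariski dense in $G$. But this monodromy fixes a point of $\sD'$. Hence $\sD'$ is a point and $\mathsf A'$ is compact. The leaves in $W$ are now the preimages of the horizontal leaves of a flat principal $\mathsf A'$-bundle, and we have seen that these meet the fibers discretely. So the monodromy in $\mathsf A'$ is finite, which contradicts its Zariski density.
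\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Let $H$ be a psh form on $\sE^*$. Apply Proposition \ref{prop:hol} with $\iota=\mathrm{id}$. The endomorphism $\sigma$ of $E^*$ is self-adjoint and holomorphic along $\sT$, so it is parallel along $\sT$. By Proposition \ref{prop:fol}(i) the bundle $E_\fa$ is flat on plaques. Applying Proposition \ref{prop:fol}(ii) on almost every plaque, we get $\sigma=\sigma_\fa\otimes\mathrm{id}$, with $\sigma_\fa$ parallel along $\sT$.

If $\fa=0$, then $\sT=T_U$ and $\sigma$ is a constant. Otherwise
\[
\psi(y,e)=\frac{h(\sigma_\fa e^*,e^*)}{h(e^*,e^*)}
\]
is a basic function on $\Sigma_\fa$. Proposition \ref{prop:ergodic}, applied to $\arctan\psi$, shows that $\psi$ is a constant $\lambda$. By polarization $\sigma_\fa=\lambda\cdot\mathrm{id}$. In both cases $H$ is a constant multiple of $h$ almost everywhere, and hence everywhere by plurisubharmonicity. \qed

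\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $U\subset Y$ be a dense open set over which $f$ is smooth, of relative dimension $q$. The connected algebraic monodromy group of $\bigoplus_jR^{q+j}f_*\QQ$ is semisimple, and its Lie algebra is a subvariation of the endomorphisms \cite{De1,An}. Let $G$ be its simply connected cover. A product of neat arithmetic subgroups $\Lambda_i$ maps injectively onto an arithmetic subgroup of the algebraic monodromy group. So, after replacing $U$ by a finite \'etale cover, the monodromy lifts to $\prod\Lambda_i$ and we have a $G$-variation.

Shrink $U$ and choose the compactification $Y'$ so that all the $p_I$ are morphisms. By \cite[Theorem 2.6]{Ko}, $R^jf'_*\omega_{X'/Y'}$ is the canonical extension of the last step $F^q$ of the Hodge filtration of $R^{q+j}f'_*\CC$. This variation is a direct sum of irreducible complex variations, and the Hodge decomposition on an irreducible local system is unique up to shift \cite[Proposition 1.13]{De2}. Hence $R^jf'_*\omega_{X'/Y'}$ is a direct sum of bundles $\sE_V$, and it suffices to treat one of them.

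Choose $I\subset\{1,\dots,r\}$ maximizing $d(I)-c(I)$, and minimal for inclusion with this property. Put $p=p_I$ and $\sR=\sE_{V_I}$, and let $\sB$ be the Hodge bundle of $V_{I^c}$ on $Z_I$. By (H1),
\[
\sE_V\simeq\sR\otimes p^*\sB .
\]

For the $G_{I^c}$-variation on $Z_I$ and $J\subset I^c$, the role of $d(J)$ is played by $d(I\cup J)-d(I)$. This is at most $c(J)$, by maximality and the additivity of $c$. So $\sB$ is big by Proposition \ref{prop:big}.

By minimality,
\begin{equation}\label{eq:min}
d(I)-d(J)>c(I)-c(J)\qquad\text{for all }J\subsetneq I .
\end{equation}
Let $F$ be a very general fiber of $p$. Its connected monodromy group is $G_J$ for some $J\subset I$, and $d(I)=\dim F\leq d(J)$. So $J=I$ by \eqref{eq:min}. We thus have a $G_I$-variation on $F\cap U$, and \eqref{eq:min} is the hypothesis of Theorem \ref{thm:rigid} for it. Therefore $\sR|_F$ is metrically rigid.

Finally, the left side of \eqref{eq:min} is the generic rank of the $\fg_{I\smallsetminus J}$-component of $\theta$ on $T_F$. Its rank on $T_{Y'}$ can only be larger. So the hypothesis of Theorem \ref{thm:rigid} also holds for the $G_I$-variation on $U$, and $\sR$ is metrically rigid on $Y'$. \qed

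\section{Further applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:semiample}]
A direct sum is generically semi-ample if and only if each summand is, and the pullback of a big bundle by a fibration is generically semi-ample. This proves one implication.

Conversely, suppose that $\sR\otimes p^*\sB$ is generically semi-ample, in the notation of \S\ref{sec:proof}. Then so is $\sR|_F$. Hence some section of some $S^m\sR|_F$ does not vanish identically on $\Sigma^*$. Let $V^{(m)}\subset S^mV_I$ be the irreducible summand generated by $e^m$, for $e$ a highest weight vector. The section has a nonzero component $s$ in $\sE_{V^{(m)}}|_F$.

The representations $V^{(m)}$ and $V_I$ have the same function $c$, so $\sE_{V^{(m)}}|_F$ is metrically rigid. The psh form $u\mapsto|u(s)|^2$ is therefore a multiple of $h$. It follows that $E_{V^{(m)}}$ has rank one and curvature zero on $F\cap U$. By (H3) it is a flat subbundle, so $V^{(m)}$ has dimension one. Thus $V_I$ is trivial and $\sR\simeq\sO_{Y'}$.
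\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
On a finite \'etale cover of $U$ we have an $\mathrm{Sp}_{2g}$-variation, and $V$ is the standard representation. Here $r=1$ and $\fg^{-1}=S^2E^*$, so $c(\{1\})=g$ and $k=n-g$. The family has $n-d(\emptyset)$ moduli. The hypothesis thus says that $d(\emptyset)<k$.

(i) Theorem \ref{thm:rigid} applies to $V$ and to each $S^mV$. Metric rigidity descends to $Y$, because psh forms pull back. The hypothesis forces $g\geq2$. So a nonzero section of $S^m\sE$ would give a nonzero degenerate psh form on the dual, which is impossible.

(ii) In Proposition \ref{prop:fol} we have $\fa=0$, since otherwise $\sT=\ker\theta$ would have rank $d(\emptyset)<k$. Hence $\sT=T_Y$. Let $H$ be the psh form on $\sF^*$, and $\iota\colon\sE^*\to\sF^*$ the dual of the given morphism. By (i) we can scale $H$ so that $\iota^*H=h$. The map $\sigma$ of Proposition \ref{prop:hol} is holomorphic on a Zariski open set, as can be checked on the cover. It satisfies $\sigma\iota=\mathrm{id}$ and $|\sigma w|_h\leq|w|_H$.

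For a local section $w$ of $\sF^*$ the function $|w|_H$ is locally bounded on $Y$. By (H2) the coefficients of $\sigma w$ are $O(\ell^N)$, so they extend holomorphically. Thus $\sigma$ is a morphism $\sF^*\to\sE^*$, and its dual is the required splitting.

(iii) Apply (ii) to the Hodge bundle $\sE'$ of $\sA'$, with its Hodge metric suitably scaled. The splitting is an isometric holomorphic embedding $\jmath\colon E\to E'$. Let $(V',S')$ be the variation of $\sA'$. Let $W\subset V\oplus V'$ be the span of the vectors $(e,\jmath e)$, for $e\in E_y$ and $y\in\tilde U$. It is stable under monodromy, and by polarization it is isotropic for $S\oplus(-S')$.

Since $V$ is irreducible and not isotropic, $W$ surjects onto $V$ and injects into $V'$. By semisimplicity $B=\operatorname{Hom}_{\pi_1(U)}(V,V')$ is nonzero. It is the complexification of a rational Hodge structure of weight $0$, and $V\otimes B$ is a subvariation of $V'$. As $V'$ only has the types $(1,0)$ and $(0,1)$, and $V$ has both, $B$ is of type $(0,0)$. By \cite[4.4.3]{De1} a multiple of a nonzero rational element of $B$ comes from a surjective homomorphism $\sA'\to\sA$.
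\end{proof}

\begin{rmk}
Let $Y$ be a smooth projective variety, generically finite and surjective over the stack $\overline{\mathcal M}_g$, with $g\geq3$, and let $\sE$ be the Hodge bundle. For the $j$-th fundamental representation of $\mathrm{Sp}_{2g}$ one has $\sE_V=\bigwedge^j\sE$ and $c=jg-\binom j2$. Comparing with $3g-3$, we find that $\sE$ and $\bigwedge^2\sE$ are metrically rigid, while $\bigwedge^j\sE$ is big for $3\leq j\leq g$.
\end{rmk}

\begin{rmk}
Suppose that $U$ maps to a Hilbert modular variety, with Zariski dense monodromy and image of dimension at least two. The Hodge bundle is a sum of line bundles, each with $c=1$. By Theorem \ref{thm:rigid} the first Chern class of each of them contains exactly one closed positive current. This is the simplest case in which $\sT\neq T_Y$.
\end{rmk}

\begin{rmk}
Let $U$ be a neat arithmetic quotient of an irreducible bounded symmetric domain, and $V$ the adjoint representation of the noncompact factor. Then $E=\Omega^1_U$, and $c<n$ exactly when the domain has rank at least two. For compact $U$, Theorem \ref{thm:rigid} gives back Mok's theorem \cite{Mo1} in this case.
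\end{rmk}

\end{document}
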